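\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[margin=2.7cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\Hardy}{\mathcal{H}^1}
\renewcommand{\S}{\mathcal{S}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Det}{\operatorname{Det}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\e}{\varepsilon}
\newcommand{\pl}{\partial}

\begin{document}

\title{The bending energy of a non-Euclidean plate\\ and the Hardy norm of its curvature}
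\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine, up to constants, how the minimal elastic energy of a thin non-Euclidean plate depends on its curvature, in all codimensions above an absolute threshold. For weakly curved plates of thickness $h\to0$ it is comparable to $h^2$ times the norm of the Gaussian curvature in the Hardy space $\Hardy$. The upper bound comes from a version of Nash's theorem at the critical regularity: a closed surface with bounded conformal factor has a $W^{2,2}$ isometric embedding in $\R^N$ if and only if its curvature belongs to $\Hardy$. This is a converse to the theorem of M\"uller and \v{S}ver\'ak. The proof also shows that every function in $\Hardy(\R^2)$ is a sum of a fixed finite number of Jacobians.
\end{abstract}

\tableofcontents

\section{Introduction and main results}

\subsection{Non-Euclidean elasticity}

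A pre-stressed elastic body is described by an $n$-dimensional Riemannian manifold $(\M,G)$. A configuration $u:\M\to\R^n$ has the energy
\[
E_\M[u]=\fint_\M\dist^2\big(du,\SO(G,\mathfrak e)\big)\,d\mathrm{Vol}_G,
\]
where $\SO(G,\mathfrak e)$ is the bundle of orientation-preserving linear isometries $T_x\M\to\R^n$. Curvature prevents this energy from vanishing, and one would like to estimate $\inf E_\M$ in terms of the curvature.

Maor and Shachar \cite{MS18} posed this problem and solved it for shrinking balls, where the answer is $h^4$ times a squared norm of the curvature tensor at the centre. Kr\"omer and M\"uller \cite{KrM25} obtained a formula of the same type for rods. For bodies that are not thin, Lewicka and Mahadevan \cite{LM22} proposed an answer in terms of the $H^{-2}$ norm of the curvature, and Kupferman and Maor \cite{KM24} confirmed it in the limit of small curvature. In all these regimes the leading order is a linear problem. Plates are different, since they relieve their stress by buckling.

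\subsection{Thin plates and their bending energy}

Let $(\S,g)$ be a compact oriented surface with Gaussian curvature $K$ and area form $dA$. The plate with mid-surface $\S$ in $\R^n$ is $\S_h=\S\times\{z\in\R^{n-2}:|z|\le h\}$, with the product metric. For smooth $g$, the $\Gamma$-convergence theorem of Kupferman and Solomon \cite{KS14} (see also \cite[Section 3]{MS18}) gives
\begin{equation}\label{eq:KS}
\lim_{h\to0}\frac{\inf E_{\S_h}}{h^2}
=c_n\inf\fint_\S\Big(2|\II_F|^2+\sum_{\alpha,\beta\ge3}|e_\alpha\cdot de_\beta|^2\Big)\,dA .
\end{equation}
Here $c_n>0$, and the infimum on the right is over isometric immersions $F\in W^{2,2}(\S;\R^n)$, with second fundamental form $\II_F$, and positively oriented orthonormal normal frames $e_3,\dots,e_n$ of class $W^{1,2}$. It is $+\infty$ if there are none. Maor and Shachar characterized the vanishing of this limit by a condition on the curvature. We are interested in its size. The relevant earlier results fall into three groups.

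\paragraph{Lower bounds}
The Gauss equation gives $\int|\II|^2\ge2\int|K|$, which is far from sharp when the curvature is concentrated. Kupferman, Maor and Padilla-Garza \cite{KMP25} prove lower bounds involving negative Sobolev norms of $K$. M\"uller and \v{S}ver\'ak \cite{MS95} showed that the curvature form of a complete surface with small $\int|\II|^2$ lies, in conformal coordinates, in the real Hardy space $\Hardy(\R^2)$; see also \cite{Hel02}.

\paragraph{Upper bounds}
By Nash's theorem \cite{Nas56}, a smooth metric has finite bending energy in large codimension, but the resulting bound involves more than two derivatives of $g$. Jacobowitz \cite{Jac72} reached metrics of class $C^{2,\alpha}$. For rougher metrics, convex integration gives $C^{1,\alpha}$ immersions, with no control of $\II$; see K\"all\'en \cite{Kal78} and, for recent results and their consequences for thin films, Lewicka and Li \cite{LL26}. Recent preprints show that smooth closed surfaces immerse smoothly in $\R^4$ \cite{OAI26a}, and that a smooth metric need not do so in $\R^3$, even locally \cite{OAI26b}. Cheng \cite{Che26} showed that a bound on the curvature gives no bound on $\sup|\II|$, in any codimension. We know of no upper bound for \eqref{eq:KS} in terms of a norm of the curvature that matches a lower bound.

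\paragraph{Jacobians}
Coifman, Lions, Meyer and Semmes \cite{CLMS93} proved that the Jacobian of a planar map with gradient in $L^2$ lies in $\Hardy(\R^2)$, and that every element of $\Hardy$ is an infinite series of such Jacobians. They asked whether one Jacobian suffices; see \cite{Iwa97,Lin17,Hyt21} for this problem and its variants. As far as we know, it had not been shown that finitely many suffice.

\subsection{Main results}

Let $\D$ be the unit disc and $\delta$ the Euclidean metric. For $g=e^{2\varphi}\delta$ we have $K\,dA=-\Delta\varphi\,dx$, and we set
\[
\|K\,dA\|_{\Hardy(\D)}:=\inf\big\{\|f\|_{\Hardy(\R^2)}: f=-\Delta\varphi\text{ on }\D\big\}.
\]

\begin{theorem}\label{thm:energy}
There exist $N\in\mathbb N$ and $\e_0>0$ with the following property. Let $\S=\overline\D$ carry a smooth metric $g=e^{2\varphi}\delta$ with $\|\varphi\|_\infty\le\e_0$.
\begin{enumerate}
\item For every $n\ge3$,
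\[
\lim_{h\to0}h^{-2}\inf E_{\S_h}\ge c\,\|K\,dA\|_{\Hardy(\D)} .
\]
\item If $n\ge N$ and $\|K\,dA\|_{\Hardy(\D)}\le\e_0$, then
\[
\lim_{h\to0}h^{-2}\inf E_{\S_h}\le C\,\|K\,dA\|_{\Hardy(\D)} .
\]
\end{enumerate}
The positive constants $c$ and $C$ depend only on $n$.
\end{theorem}

Part 1 follows the argument of \cite{MS95}. The new statement is part 2.

\begin{remark}
In contrast with the $h^4$ regime, the energy is linear in the curvature and is not the integral of a local density. If $K$ has one sign and is supported in $\frac12\D$, Stein's theorem \cite{Ste69} identifies the Hardy norm with the $L\log L$ norm. The energy is then comparable to
\[
h^2\int|K|\log\Big(e+\frac{|K|}{\|K\|_{L^1}}\Big)\,dA .
\]
\end{remark}

The same construction identifies the metrics that have finite bending energy, with no smallness assumption. Let $g_0$ be a smooth metric on a surface and let $g=e^{2\varphi}g_0$ with $\varphi\in L^\infty$. We say that $g$ has \emph{curvature in $\Hardy$} if every point has isothermal coordinates, $g=e^{2\psi}\delta$, in which $\Delta\psi$ agrees near that point with a function in $\Hardy(\R^2)$.

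\begin{theorem}\label{thm:nash}
There exists $N\in\mathbb N$ such that, for every closed surface $\S$ and every $g=e^{2\varphi}g_0$ as above, the following are equivalent.
\begin{enumerate}
\item $g$ is induced by a map in $W^{2,2}(\S;\R^n)$ for some $n$.
\item $g$ is induced by an injective map in $W^{2,2}(\S;\R^N)$.
\item $g$ has curvature in $\Hardy$.
\end{enumerate}
\end{theorem}

Both theorems rest on a result for the small-slope version of the Gauss equation. For $v:\R^2\to\R^p$ write $\Det\nabla^2v=\sum_{\alpha=1}^p\det\nabla^2v^\alpha$.

\begin{theorem}\label{thm:hessian}
There exist $p\in\mathbb N$ and $C>0$ such that for every $f\in\Hardy(\R^2)$ there is $v\in W^{2,2}_{\rm loc}(\R^2;\R^p)$ with
\[
\Det\nabla^2v=f,\qquad\|\nabla^2v\|_{L^2}^2\le C\|f\|_{\Hardy}.
\]
In particular, $f$ is the sum of the Jacobians of the $p$ planar maps $\nabla v^\alpha$.
\end{theorem}

After minimization over the in-plane displacement, the F\"oppl--von K\'arm\'an energy of an infinite plate with curvature $f$ becomes, up to constants,
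\[
I_h[v]=\|\Det\nabla^2v-f\|^2_{\dot H^{-2}}+h^2\|\nabla^2v\|_{L^2}^2 .
\]
Theorem~\ref{thm:hessian} and the estimate $\|\Det\nabla^2v\|_{\Hardy}\lesssim\|\nabla^2v\|^2_{L^2}$ of \cite{CLMS93} immediately give its minimum for every thickness.

\begin{corollary}
In codimension $p$, with constants independent of $f$ and $h$,
\[
\inf I_h\ \simeq\ \inf_{f=f_1+f_2}\Big(\|f_1\|_{\dot H^{-2}}^2+h^2\|f_2\|_{\Hardy}\Big).
\]
\end{corollary}

The proofs do not use a Nash-type iteration. At the critical regularity, each round of such an iteration interacts with the earlier ones, unless it is given new normal directions. Instead we solve the equation only once, with a small relative error, but in a way that depends continuously on the data. Brouwer's fixed point theorem then removes the error without raising the codimension.

\paragraph{Open questions}
\begin{enumerate}
\item Our $N$ is large, and the upper bound says nothing about plates in $\R^3$. What is the least admissible $N$? Theorem~\ref{thm:hessian} likewise leaves open the question of a single Jacobian.
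\item Can the smallness of the Hardy norm be dropped from part 2 of Theorem~\ref{thm:energy}? Does the corollary hold for $E_{\S_h}$ itself?
\item Which functional of the curvature governs \eqref{eq:KS} for mid-surfaces of dimension three or more?
\end{enumerate}

\paragraph{Structure of this paper}
Section~\ref{sec:approx} constructs the approximate solutions and proves Theorem~\ref{thm:hessian}. Section~\ref{sec:conformal} turns them into isometric immersions of conformal metrics on the plane. Section~\ref{sec:proofs} proves Theorems~\ref{thm:energy} and~\ref{thm:nash}.

\section{Hessian determinants with prescribed sum}\label{sec:approx}

We first fix notation and list the standard facts that we use; see \cite{Ste93,Mey92,FJ90}.
\begin{itemize}
\item $\|\cdot\|_r$ is the norm of $L^r(\R^2)$, and two-forms are identified with functions. A dyadic square $Q$ has side $\ell_Q$ and lower left corner $x_Q$. For a function $\Theta$ we write $\Theta_Q(x)=\Theta((x-x_Q)/\ell_Q)$.

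\item Fix compactly supported tensor product wavelets $\psi^1,\psi^2,\psi^3$ of class $C^4$. Each has a one-dimensional factor with at least two vanishing moments. Hence each equals $-\frac12\pl_2^2\Theta$ or $-\frac12\pl_1^2\Theta$ for some $\Theta\in C^4_c(B(0,c_0))$. For $f=\sum f_Q^i\psi^i_Q$ put
\[
Sf=\Big(\sum_{i,Q}|f^i_Q|^21_Q\Big)^{1/2},\qquad\|f\|:=\|Sf\|_1 .
\]
This is an equivalent norm on $\Hardy$. For a finite set $\Gamma$ of wavelets, the coordinate projection $\Pi_\Gamma$ onto their span $X_\Gamma$ has norm at most $1$.

\item A function with mean zero, supported in a disc of radius $r$, satisfies $\|f\|\lesssim r\|f\|_2$. Bounded sets of $\Hardy$ are relatively compact under distributional convergence, and the limits obey the same bound up to a constant.

\item By \cite{CLMS93}, for $1<r<\infty$,
\begin{equation}\label{eq:CLMS}
\|da\wedge db\|\le C_r\|\nabla a\|_r\|\nabla b\|_{r/(r-1)} .
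\end{equation}

\item The second derivatives of $\Theta$ are $C^1$ functions with compact support and mean zero. Littlewood--Paley theory therefore gives the first of the following estimates. The second, for $a_Q\ge0$, follows by duality from the maximal theorem:
\begin{equation}\label{eq:L4}
\begin{gathered}
\Big\|\nabla^2\sum a_Q\ell_Q^2\Theta_Q\Big\|_4\lesssim\Big\|\Big(\sum a_Q^21_Q\Big)^{1/2}\Big\|_4,\\
\Big\|\sum a_Q1_{B(x_Q,R\ell_Q)}\Big\|_4\le C_R\Big\|\sum a_Q1_Q\Big\|_4 .
\end{gathered}
\end{equation}
\end{itemize}

The main result of this section is the following continuous approximate inverse.

\begin{proposition}\label{prop:approx}
For every $\eta>0$ there exist $p$ and $C$ such that, for every finite $\Gamma$, there is a continuous map $v:X_\Gamma\to W^{2,2}(\R^2;\R^p)$ with
\[
\|\Det\nabla^2v(e)-e\|\le\eta\|e\|,\qquad\|\nabla^2v(e)\|_2^2\le C\|e\|\qquad(e\in X_\Gamma).
\]
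\end{proposition}

It is essential that $p$ and $C$ do not depend on $\Gamma$.

\subsection{Realizing almost positive strains}

The building block is Nash's spiral \cite{Nas54}. For real $a\in C^2$ and $\mu>0$, regard $\mu^{-1}ae^{i\mu x_1}$ as a map into $\R^2$. Direct differentiation gives
\begin{equation}\label{eq:spiral}
\Det\nabla^2\big(\mu^{-1}ae^{i\mu x_1}\big)=-\tfrac12\pl_2^2(a^2)+\mu^{-2}\det\nabla^2a .
\end{equation}
The next lemma applies this to strains $A_k$ that are almost nonnegative. The strain $A_k$ has curvature of size $2^k$ and local length scale $\rho_k$.

\begin{lemma}\label{lem:levels}
Let $\Lambda\ge1$ and $\theta>0$. Suppose that for each $k\in\Z$ we are given a $1$-Lipschitz function $\rho_k\ge0$, a function $A_k\in C^2(\R^2)$ and a number $m_k$ such that, with $U_k=\{\rho_k>0\}$:
\begin{enumerate}
\item[(a)] $|U_k|\le m_k$, and $m:=\sum_k2^km_k<\infty$;
\item[(b)] $|A_k|\le\Lambda2^k\rho_k^2$, \ $|\nabla A_k|\le\Lambda2^k\rho_k$, \ and $\|\nabla^2A_k\|_4\le\Lambda2^km_k^{1/4}$;
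\item[(c)] $A_k\ge-\theta2^k\rho_k^2$;
\item[(d)] for some disc $B_*$ and numbers $m_*$, $k_*$, $\rho_*>0$, we have $U_k\subset B_*$, $m_k\le m_*$, $\rho_k=0$ for $k>k_*$, and $A_k=0$ where $\rho_k<\rho_*$.
\end{enumerate}
Then there is $v\in W^{2,2}(\R^2;\R^p)$, with $p=p(\Lambda,\theta)$, such that
\[
\Big\|\Det\nabla^2v+\tfrac12\pl_2^2\sum_kA_k\Big\|\le C\theta m,\qquad\|\nabla^2v\|_2^2\le C(\Lambda,\theta)\,m,
\]
where the first constant $C$ is absolute. If the data in (d) are fixed, and each pair $(\rho_k,A_k)$ varies continuously in $C^0\times C^2$, then $v$ varies continuously in $W^{2,2}$.
\end{lemma}

\begin{proof}
\emph{Step 1: a partition by scales.} Fix $k$ and write $\rho=\rho_k$. Let $\rho^{(j)}$ be the mollification of $\rho$ at radius $2^{-j}/10$, so that $|\rho^{(j)}-\rho|\le2^{-j}/10$. Choose a smooth $H:\R\to[0,\pi/2]$ that vanishes on $(-\infty,6/5]$ and equals $\pi/2$ on $[8/5,\infty)$. Put
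\[
\vartheta_j=H(2^j\rho^{(j)}),\qquad\chi_j=\sin\vartheta_j\cos\vartheta_{j-1}.
\]
Wherever $\vartheta_{j-1}>0$ we have $\vartheta_j=\pi/2$. Hence $\chi_j^2=\sin^2\vartheta_j-\sin^2\vartheta_{j-1}$. Moreover,
\[
\supp\chi_j\subset\{1.1\le2^j\rho\le3.4\},\qquad|\nabla^i\chi_j|\lesssim2^{ij}\quad(i\le2).
\]
In particular, different $\chi_j$ with indices of equal parity have disjoint supports. Fix $j_*$ with $2^{j_*}\rho_*\ge2$, and use only the indices $j\le j_*$. Finitely many of these $\chi_j$ are nonzero, and $\sum_j\chi_j^2=1$ on $\supp A_k$.

\emph{Step 2: one level.} Let $M\ge1$ be chosen below, and define
\[
a_j=\chi_j\big(A_k+32\,\theta\,2^k4^{-j}\big)^{1/2},\qquad\mu_j=M2^j,\qquad v_j=\mu_j^{-1}a_je^{i\mu_jx_1}.
\]
On $\{1<2^j\rho<4\}$ the expression under the root lies between $16\theta2^k4^{-j}$ and $C(\Lambda,\theta)2^k4^{-j}$, by (b) and (c). With constants depending on $\Lambda$ and $\theta$, it follows that
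\[
|a_j|\lesssim2^{k/2-j},\qquad|\nabla a_j|\lesssim2^{k/2},\qquad|\nabla^2a_j|\lesssim2^j\big(2^{k/2}+2^{-k/2}|\nabla^2A_k|\big).
\]
Let $V_k=(\sum_{j\text{ even}}v_j,\ \sum_{j\text{ odd}}v_j)$. This is a map into $\R^4$ that vanishes outside $U_k$, and
\[
|\nabla^2V_k|\lesssim M2^{k/2}+2^{-k/2}|\nabla^2A_k| .
\]
By (a), (b) and H\"older's inequality,
\begin{equation}\label{eq:Vk}
\|\nabla^2V_k\|_r\le C(\Lambda,\theta,M)\,2^{k/2}m_k^{1/r}\qquad(r=\tfrac43,\,2,\,4).
\end{equation}
By \eqref{eq:spiral},
\[
\Det\nabla^2V_k+\tfrac12\pl_2^2A_k=-16\,\theta\,2^k\sum_j4^{-j}\pl_2^2(\chi_j^2)+\sum_j\mu_j^{-2}\det\nabla^2a_j .
\]
To estimate the first sum, split $\chi_j^2$ by a partition of unity subordinate to discs of radius $2^{-j}/10$. Each piece of $4^{-j}\pl_2^2(\chi_j^2)$ is bounded and has mean zero, so its Hardy norm is at most a constant times the area of its disc. The discs that meet $\supp\chi_j$ lie in $\{1/2<2^j\rho<5\}$, and these sets have bounded overlap as $j$ varies. The first term therefore has norm at most $C\theta2^k|U_k|$, with $C$ absolute.

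By \eqref{eq:CLMS}, the second term has norm at most
\[
C\sum_j\mu_j^{-2}\|\nabla^2a_j\|_2^2\le C(\Lambda,\theta)M^{-2}2^km_k .
\]
We fix $M=M(\Lambda,\theta)$ so that this is at most $\theta2^km_k$.

\emph{Step 3: all levels.} For an integer $D$, let $v$ be the map into $(\R^4)^D$ whose $s$-th component is $\sum_{k\equiv s\ (\mathrm{mod}\ D)}V_k$. Then $\Det\nabla^2v-\sum_k\Det\nabla^2V_k$ consists of bilinear terms in $V_k$ and $V_l$, with $l-k$ a positive multiple of $D$. These terms are sums of Jacobians. By \eqref{eq:CLMS} and \eqref{eq:Vk}, the term for $(k,l)$ has norm at most
\[
C\|\nabla^2V_k\|_4\|\nabla^2V_l\|_{4/3}\le C(\Lambda,\theta)\,2^{-(l-k)/4}\,(2^km_k)^{1/4}(2^lm_l)^{3/4}.
\]
The sum of these bounds is at most $C(\Lambda,\theta)2^{-D/4}m$, which is less than $\theta m$ for $D=D(\Lambda,\theta)$ large. The same products control the cross terms in $\|\nabla^2v\|_2^2$. This proves both estimates, with $p=4D$.

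Finally, each $V_k$ is a finite sum of terms that depend continuously on $(\rho_k,A_k)$. All $V_k$ are supported in $B_*$, and $\|\nabla^2V_k\|_2\lesssim2^{k/2}m_*^{1/2}$. Hence the series over $k\le k_*$ converges uniformly in the data, and $v$ is continuous.
\end{proof}

The lemma also holds with $x_1$ and $x_2$ exchanged.

\subsection{An almost flat positive strain}

Spirals only produce positive strains. To reach strains of either sign, we add a positive strain that carries almost no curvature.

\begin{lemma}\label{lem:slack}
For every $R\ge c_0$ there are nonnegative $A_*,B_*\in C_c^\infty(B(0,3R))$ with $A_*,B_*\ge|\Theta|$ and
\[
\|\pl_2^2A_*+\pl_1^2B_*\|\le CR^{-1/10}.
\]
\end{lemma}

\begin{proof}
Let $\gamma=1/10$ and $\langle x\rangle=(1+|x|^2)^{1/2}$, and set
\[
\Psi=(x_1^2-x_2^2)\langle x\rangle^{-\gamma},\qquad A=\pl_1^2\Psi,\qquad B=-\pl_2^2\Psi .
\]
Then $\pl_2^2A+\pl_1^2B=0$. The product rule gives
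\[
A,\,B\ge\big(2-4\gamma-\gamma(\gamma+3)\big)\langle x\rangle^{-\gamma}\ge\langle x\rangle^{-\gamma}.
\]
Multiply $A$ and $B$ by a large fixed constant and by $\zeta(x/R)$, where $\zeta\ge0$ is smooth, equals $1$ on $B(0,1)$ and vanishes outside $B(0,2)$. For the resulting $A_*$ and $B_*$, the function $\pl_2^2A_*+\pl_1^2B_*$ has mean zero, is supported in $\{R\le|x|\le2R\}$, and is bounded by $CR^{-2-\gamma}$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:approx}}

The operator $\Det\nabla^2$ is additive under direct sums of maps. We may therefore treat the three types of wavelets separately, and by symmetry assume that
\[
e=\sum_{Q\in\Q}e_Q\psi_Q,\qquad\psi=-\tfrac12\pl_2^2\Theta,
\]
with $\Q$ a finite family of squares. Put $e_Q=0$ for $Q\notin\Q$.

\paragraph{Splitting the data}
We use a variant of the Davis decomposition of martingales \cite{Dav70}. Let $J$ be a large integer, and let $Q'$ be the dyadic ancestor of $Q$ with side $2^J\ell_Q$. Define
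\[
s_Q=\Big(\sum_{P\supseteq Q}e_P^2\Big)^{1/2},\qquad d_Q=e_Q\,\frac{s_{Q'}}{s_Q},\qquad b_Q=e_Q-d_Q,
\]
with $d_Q=0$ when $s_Q=0$. These numbers depend continuously on $e$. Since $|e_Q|\le s_Q$,
\[
|d_Q|\le\min(|e_Q|,s_{Q'}),\qquad|b_Q|\le s_Q-s_{Q'} .
\]
The sum of $s_Q-s_{Q'}$ over the squares containing $x$ telescopes to $J\,Se(x)$. Hence
\begin{equation}\label{eq:ell1}
\sum_Q|b_Q|\,|Q|\le J\|e\| .
\end{equation}

\paragraph{Sorting into levels}
Fix continuous functions $\kappa,\sigma:[0,\infty)\to[0,1]$ as follows. The function $\kappa$ is supported in $[1/2,2]$, with $\sum_k\kappa(2^{-k}t)=1$ for $t>0$. The function $\sigma$ vanishes on $[0,1/4]$ and equals $1$ on $[1/2,\infty)$. Given functions $W_Q$, heights $t_Q\ge0$ and radii $r_Q$, with $W_Q=0$ whenever $t_Q=0$, define
\begin{equation}\label{eq:levels}
A_k=\sum_{Q\in\Q}\kappa(2^{-k}t_Q)W_Q,\qquad
\rho_k(x)=\max_{Q\in\Q}\big(\sigma(2^{-k}t_Q)\,r_Q-|x-x_Q|\big)_+ .
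\end{equation}
Then $\sum_kA_k=\sum_QW_Q$, and $\rho_k$ is $1$-Lipschitz. Say that $Q$ has \emph{level} $k$ if $\kappa(2^{-k}t_Q)\ne0$. In that case
\[
2^{k-1}\le t_Q\le2^{k+1},\qquad\rho_k(x)\ge r_Q-|x-x_Q| .
\]
Also, $U_k$ is covered by the discs $B(x_Q,r_Q)$ with $t_Q>2^{k-2}$.

In both applications below, $W_Q$ and $t_Q$ depend continuously on $e$, the radius $r_Q$ is fixed, and $\rho_k\ge\ell_Q$ on $\supp W_Q$ when $Q$ has level $k$. Thus condition (d) of Lemma~\ref{lem:levels} holds locally uniformly in $e$, and the maps provided by that lemma are continuous in $e$.

\paragraph{The part $d$}
Apply \eqref{eq:levels} with
\[
W_Q=d_Q\ell_Q^2\Theta_Q,\qquad t_Q=s_{Q'},\qquad r_Q=(c_0+1)2^J\ell_Q .
\]
If $t_Q>2^{k-2}$, then $Q'\subset\{Se>2^{k-2}\}$, and $B(x_Q,r_Q)$ lies in a fixed dilate of $Q'$. Passing to the maximal squares $Q'$, we see that (a) holds with
\[
m_k=C\,|\{Se>2^{k-2}\}|,\qquad m\le C\|e\|,
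\]
and with constants \emph{independent of $J$}.

If $Q$ has level $k$, then $|d_Q|\le2^{k+1}$, and $2^J\ell_Q\le\rho_k$ on $\supp W_Q$. Boundedly many squares of each size contribute at a given point, so
\[
|A_k|\le C4^{-J}2^k\rho_k^2,\qquad|\nabla A_k|\le C2^{-J}2^k\rho_k .
\]
Next, let $Q_0$ be the smallest square of level $k$ that contains a given point $x$. The squares $Q\supseteq Q_0'$ contribute at most $s_{Q_0'}^2\le4^{k+1}$ to $\sum d_Q^2$. There are at most $J$ other squares of level $k$ containing $x$, and each contributes at most $4^{k+1}$. Therefore
\[
\sum_{Q\text{ of level }k}d_Q^21_Q\le(J+1)\,4^{k+1}\,1_{\{Se>2^{k-2}\}} .
\]
By \eqref{eq:L4}, conditions (b) and (c) hold with $\Lambda=C(J)$ and $\theta=C4^{-J}$. Lemma~\ref{lem:levels} gives a map $v_d$ with
\[
\Big\|\Det\nabla^2v_d-\sum d_Q\psi_Q\Big\|\le C4^{-J}\|e\| .
\]
We fix $J$ so that the right-hand side is at most $\eta\|e\|/3$.

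\paragraph{The part $b$}
With $A_*,B_*$ from Lemma~\ref{lem:slack}, define the nonnegative functions
\[
W_Q=\ell_Q^2\big(b_Q\Theta_Q+|b_Q|(A_*)_Q\big),\qquad W_Q'=\ell_Q^2\,|b_Q|\,(B_*)_Q .
\]
By scaling and \eqref{eq:ell1},
\[
\Big\|\sum b_Q\psi_Q+\tfrac12\pl_2^2\sum W_Q+\tfrac12\pl_1^2\sum W_Q'\Big\|\le CR^{-1/10}J\|e\| .
\]
We fix $R$ so that this is at most $\eta\|e\|/3$. Apply \eqref{eq:levels} to the functions $W_Q$, with
\[
t_Q=\sum_{P\supseteq Q}|b_P|,\qquad r_Q=(3R+1)\ell_Q .
\]
Let $T=\sum|b_Q|1_Q$. As before, (a) holds with $m_k=C_R|\{T>2^{k-2}\}|$, and $m\le C_RJ\|e\|$ by \eqref{eq:ell1}. If $Q$ has level $k$, then $|b_Q|\le2^{k+1}$, and $\ell_Q\le\rho_k$ on $\supp W_Q$. This gives the pointwise bounds in (b). Moreover,
\[
\sum_{Q\text{ of level }k}|b_Q|1_Q\le2^{k+1}\,1_{\{T>2^{k-2}\}},
\]
so the second estimate in \eqref{eq:L4} gives the $L^4$ bound in (b), with $\Lambda=C_R$.

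Now $A_k\ge0$, so (c) holds for \emph{every} $\theta>0$. Choosing $\theta$ small in terms of $\eta$, $J$ and $R$, we obtain a map whose $\Det\nabla^2$ approximates $-\frac12\pl_2^2\sum W_Q$ to within $\eta\|e\|/6$. We treat $\sum W_Q'$ in the same way, with the coordinates exchanged.

The direct sum of the three maps has the required properties. All parameters were chosen in terms of $\eta$ alone. \qed

\subsection{Removing the error (proof of Theorem~\ref{thm:hessian})}

\begin{lemma}\label{lem:brouwer}
Let $f\in\Hardy$, and let $\Gamma_1\subset\Gamma_2\subset\cdots$ be finite sets that exhaust the wavelet basis. For each $i$, let $\mathcal N_i$ map the ball $\{e\in X_{\Gamma_i}:\|e\|\le2\|f\|\}$ into $\Hardy$. Assume that $\Pi_{\Gamma_i}\mathcal N_i$ is continuous and that $\|\mathcal N_i(e)-e\|\le\|f\|$ on this ball. Then there are points $e^{(i)}$ in these balls such that $\mathcal N_i(e^{(i)})\to f$ in the sense of distributions.
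\end{lemma}

\begin{proof}
The continuous map $e\mapsto\Pi_{\Gamma_i}(f+e-\mathcal N_i(e))$ sends the ball into itself. By Brouwer's theorem it has a fixed point $e^{(i)}$, and then $\Pi_{\Gamma_i}\mathcal N_i(e^{(i)})=\Pi_{\Gamma_i}f$. The sequence $\mathcal N_i(e^{(i)})$ is bounded in $\Hardy$. Each of its limit points lies in $\Hardy$ and has the same wavelet coefficients as $f$.
\end{proof}

Apply the lemma with $\mathcal N_i(e)=\Det\nabla^2v(e)$, where $v$ is given by Proposition~\ref{prop:approx} for $\Gamma_i$ and $\eta=1/2$. We obtain maps $v_i$ with $\|\nabla^2v_i\|_2^2\le C\|f\|$ and $\Det\nabla^2v_i\to f$. After subtracting affine functions, a subsequence converges weakly in $W^{2,2}_{\rm loc}$ to a map $v$. Jacobians are continuous in the sense of distributions under weak $W^{1,2}$ convergence, so $\Det\nabla^2v=f$. This proves Theorem~\ref{thm:hessian}.

\section{Isometric immersions of conformal metrics on the plane}\label{sec:conformal}

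For $f\in\Hardy(\R^2)$, let $\varphi_f(x)=-\frac1{2\pi}\langle\log|x-\cdot|,f\rangle$ be its Newtonian potential, defined by the duality between $\mathrm{BMO}$ and $\Hardy$. This function is continuous, solves $-\Delta\varphi_f=f$, and satisfies $\|\varphi_f\|_\infty+\|\nabla\varphi_f\|_2\lesssim\|f\|$ \cite{MS95}. In this section we prove the following.

\begin{theorem}\label{thm:plane}
There exist $n_0$, $\e_1>0$ and $C$ such that, whenever $\|f\|\le\e_1$, there are $F\in W^{2,2}_{\rm loc}(\R^2;\R^{n_0})$ and $q=(e_1,\dots,e_{n_0})\in W^{1,2}_{\rm loc}(\R^2;\SO(n_0))$ with
\[
dF=e^{\varphi_f}(e_1\,dx_1+e_2\,dx_2),\qquad\int_{\R^2}|\nabla q|^2\,dx\le C\|f\| .
\]
\end{theorem}

Thus $F$ is an isometric immersion of $e^{2\varphi_f}\delta$, and $e_3,\dots,e_{n_0}$ is a normal frame.

We shall use the structure equations. Let $\varphi$ be bounded, let $\varphi$ and $q$ be of class $W^{1,2}_{\rm loc}$, and put $\Omega=q^{-1}dq$, so that $\Omega_{ij}=e_i\cdot de_j$. Taking components in the frame shows that $e^\varphi(e_1dx_1+e_2dx_2)$ is closed if and only if
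\begin{align}
\Omega_{\alpha1}\wedge dx_1+\Omega_{\alpha2}\wedge dx_2&=0\qquad(\alpha\ge3),\label{eq:sym}\\
\Omega_{12}&=\pl_2\varphi\,dx_1-\pl_1\varphi\,dx_2 .\label{eq:omega}
\end{align}
Differentiating \eqref{eq:omega} gives the Gauss equation
\begin{equation}\label{eq:gauss}
-\Delta\varphi=de_1\wedge de_2,
\end{equation}
where a scalar product of the values is understood. The derivation of \eqref{eq:omega} and \eqref{eq:gauss} from closedness uses only $e_1$ and $e_2$. It remains valid for an indefinite scalar product on the target.

\subsection{Frames with a prescribed linear part}

The maps of Section~\ref{sec:approx} need not have uniformly small gradients, so we cannot use their graphs. Instead, we build a rotating frame scale by scale, following an idea from Tao's gauge construction for wave maps \cite{Tao01}. Let $\dot W^{1,2}$ be the space of $\mathfrak{so}(n)$-valued functions with gradient in $L^2$, modulo constants. In this subsection, constants may depend on $n$.

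\begin{lemma}\label{lem:frame}
There is a map $\beta\mapsto Z(\beta)$ from the unit ball of $\dot W^{1,2}$ to the $\mathfrak{so}(n)$-valued one-forms of class $L^2$, with $Z(0)=0$, such that:
\begin{enumerate}
\item $d\beta+Z(\beta)=q^{-1}dq$ for some $q\in W^{1,2}_{\rm loc}(\R^2;\SO(n))$;
\item $\|Z(\beta)-Z(\beta')\|_2\le C(\|\nabla\beta\|_2+\|\nabla\beta'\|_2)\,\|\nabla(\beta-\beta')\|_2$;
\item $\|dZ(\beta)+d\beta\wedge d\beta\|\le C\|\nabla\beta\|_2^3$.
\end{enumerate}
\end{lemma}

\begin{proof}
It suffices to consider $\beta\in C_c^\infty$. Indeed, part 2 extends $Z$ by density, and parts 1 and 3 pass to the limit by weak compactness in $W^{1,2}_{\rm loc}$ and in $\Hardy$.

\emph{Construction.} Let $\beta_t=e^{t\Delta}\beta$, and write a dot for $\pl_t$. Since $\|\dot\beta_t\|_\infty$ is integrable on $(0,\infty)$, we can solve
\[
\dot q_t=q_t\dot\beta_t,\qquad q_\infty=I .
\]
Put $Z_t=q_t^{-1}dq_t-d\beta_t$ and $Y_t=[d\beta_t,\dot\beta_t]$. Then $\dot Z_t=[Z_t,\dot\beta_t]+Y_t$, that is,
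\[
\pl_t(q_tZ_tq_t^{-1})=q_tY_tq_t^{-1}.
\]
We define $Z(\beta)=Z_0$, so that part 1 holds with $q=q_0$. With $r_t=q_0^{-1}q_t$,
\begin{equation}\label{eq:Z}
Z(\beta)=-\int_0^\infty r_tY_tr_t^{-1}\,dt .
\end{equation}

\emph{Basic estimates.} Set
\[
c(t)^2=\int|\xi|^2|\hat\beta(\xi)|^2\min\big(\sqrt t\,|\xi|,\,(\sqrt t\,|\xi|)^{-1}\big)\,d\xi .
\]
Then $c(t)\lesssim\|\nabla\beta\|_2$ and $\int_0^\infty c(t)^2\,dt/t\lesssim\|\nabla\beta\|_2^2$. The Cauchy--Schwarz inequality in Fourier variables and Plancherel's theorem give, for $i\le3$,
\[
\|\nabla^id\beta_t\|_\infty+\|\nabla^i\dot\beta_t\|_2\lesssim t^{-(1+i)/2}c(t).
\]
Consequently,
\begin{equation}\label{eq:Y}
\|\nabla^iY_t\|_2\lesssim t^{-1-i/2}c(t)^2,\qquad\|Y_t\|_\infty\lesssim t^{-3/2}c(t)^2 .
\end{equation}
In particular $\|Z_t\|_2\le\int_t^\infty\|Y_s\|_2\,ds\lesssim\|\nabla\beta\|_2^2$, and hence $\|\nabla q_t\|_2\lesssim\|\nabla\beta\|_2$ for all $t$. Since $\dot r_t=r_t\dot\beta_t$ and $r_0=I$, we get
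\begin{equation}\label{eq:r}
\|r_t-I\|_2\lesssim\sqrt t\,\|\nabla\beta\|_2,\qquad\|\nabla r_t\|_2\lesssim\|\nabla\beta\|_2 .
\end{equation}

\emph{Part 2.} Let primes denote the objects associated with $\beta'$. We have
\[
\pl_t(r_tr_t'^{-1})=r_t(\dot\beta_t-\dot\beta_t')r_t'^{-1},
\]
so $\|r_t-r_t'\|_2\lesssim\sqrt t\,\|\nabla(\beta-\beta')\|_2$. By \eqref{eq:Z},
\[
\|Z(\beta)-Z(\beta')\|_2\lesssim\int_0^\infty\big(\|Y_t-Y_t'\|_2+\|r_t-r_t'\|_2\,\|Y_t\|_\infty\big)\,dt .
\]
The claim follows from the bilinearity of $Y_t$ and the estimates above.

\emph{Part 3.} Since $dY_t=-\pl_t(d\beta_t\wedge d\beta_t)$, formula \eqref{eq:Z} gives
\[
dZ(\beta)+d\beta\wedge d\beta=-\int_0^\infty d\big(r_tY_tr_t^{-1}-Y_t\big)\,dt .
\]
Fix $t$ and put $\tau=\sqrt t$. The entries of $r_tY_tr_t^{-1}-Y_t$ are sums of products $wy$. Here $y$ is an entry of $Y_t$, and by \eqref{eq:r}
\[
\tau^{-1}\|w\|_2+\|\nabla w\|_2\lesssim\|\nabla\beta\|_2 .
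\]
Let $\zeta_B$ be a partition of unity subordinate to discs $B$ of radius $\tau$ with bounded overlap. Each $\nabla(\zeta_Bwy)$ has mean zero. By the Sobolev embedding $W^{3,2}(B)\subset C^1(\overline B)$,
\[
\|\nabla(\zeta_Bwy)\|\lesssim\tau\|\nabla(\zeta_Bwy)\|_2
\lesssim\big(\tau^{-1}\|w\|_{L^2(B)}+\|\nabla w\|_{L^2(B)}\big)\sum_{i\le3}\tau^i\|\nabla^iy\|_{L^2(B)} .
\]
Summing over $B$ and using \eqref{eq:Y}, we obtain $\|\nabla(wy)\|\lesssim\|\nabla\beta\|_2\,c(t)^2/t$. Integration in $t$ completes the proof.
\end{proof}

\begin{lemma}\label{lem:chart}
Let $n=p+2$. To every $v:\R^2\to\R^p$ with $\|\nabla^2v\|_2$ sufficiently small, one can assign a form $\Omega(v)=q^{-1}dq$, with $q\in W^{1,2}_{\rm loc}(\R^2;\SO(n))$, that satisfies \eqref{eq:sym}, $\operatorname{div}\Omega_{12}=0$, and
\[
\|\Omega(v)\|_2\le C\|\nabla^2v\|_2,\qquad\|d\Omega_{12}(v)-\Det\nabla^2v\|\le C\|\nabla^2v\|_2^3 .
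\]
The map $\nabla^2v\mapsto\Omega(v)$ is continuous in $L^2$.
\end{lemma}

\begin{proof}
Number the components of $v$ by $\alpha=3,\dots,n$. Define $\beta^v$ by
\[
\beta^v_{\alpha j}=-\beta^v_{j\alpha}=\pl_jv^\alpha\qquad(j=1,2),
\]
with all other entries zero. Then $d\beta^v$ satisfies \eqref{eq:sym}, its $(1,2)$ entry vanishes, and
\[
(d\beta^v\wedge d\beta^v)_{12}=-\Det\nabla^2v .
\]

There is a bounded linear operator $\mathcal L:L^2\to\dot W^{1,2}$ such that, for every $Z$, the form $d(\mathcal LZ)+Z$ satisfies \eqref{eq:sym} and has a divergence-free $(1,2)$ entry. Indeed, for $b=\mathcal LZ$ these conditions read
\[
\Delta b_{12}=-\operatorname{div}Z_{12},\qquad
\pl_1b_{\alpha2}-\pl_2b_{\alpha1}=-(Z_{\alpha1}\wedge dx_1+Z_{\alpha2}\wedge dx_2),
\]
and they are solved by Fourier multipliers of order $-1$.

By part 2 of Lemma~\ref{lem:frame}, the map $b\mapsto\mathcal LZ(\beta^v+b)$ is a contraction of the ball $\{\|\nabla b\|_2\le\|\nabla^2v\|_2\}$ when $\|\nabla^2v\|_2$ is small. Its fixed point depends continuously on $v$ and satisfies $\|\nabla b\|_2\lesssim\|\nabla^2v\|_2^2$. Put $\beta=\beta^v+b$ and $\Omega(v)=d\beta+Z(\beta)$. Then $d\Omega_{12}=dZ(\beta)_{12}$. The last estimate follows from part 3 of Lemma~\ref{lem:frame} and from \eqref{eq:CLMS}, applied to $d\beta\wedge d\beta-d\beta^v\wedge d\beta^v$.
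\end{proof}

\subsection{Proof of Theorem~\ref{thm:plane}}

Take $p$ and $v(e)$ from Proposition~\ref{prop:approx} with $\eta=1/4$, and let $n_0=p+2$. Put $\mathcal N_i(e)=d\Omega_{12}(v(e))$. If $\|e\|\le2\|f\|$ and $\e_1$ is small, Lemma~\ref{lem:chart} applies and gives
\[
\|\mathcal N_i(e)-e\|\le\tfrac12\|f\|+C\|f\|^{3/2}\le\|f\| .
\]
The wavelet coefficients of $\mathcal N_i(e)$ are continuous in $e$, because $\Omega(v(e))$ is continuous in $L^2$.

Lemma~\ref{lem:brouwer} now provides frames $q_i$ with $\|\nabla q_i\|_2^2\le C\|f\|$. Their forms $\Omega^i=q_i^{-1}dq_i$ satisfy \eqref{eq:sym}, $\operatorname{div}\Omega^i_{12}=0$ and $d\Omega^i_{12}\to f$. A subsequence of the $q_i$ converges, weakly in $W^{1,2}_{\rm loc}$ and strongly in $L^2_{\rm loc}$, to a map $q$ into $\SO(n_0)$. Along it, $\Omega^i\rightharpoonup\Omega=q^{-1}dq$ in $L^2$. Therefore $\Omega$ satisfies \eqref{eq:sym}, and
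\[
\operatorname{div}\Omega_{12}=0,\qquad d\Omega_{12}=f .
\]
A one-form in $L^2(\R^2)$ is determined by its divergence and its exterior derivative. Hence \eqref{eq:omega} holds with $\varphi=\varphi_f$. The form $e^{\varphi_f}(e_1dx_1+e_2dx_2)$ is thus closed and of class $W^{1,2}_{\rm loc}$, and we let $F$ be its primitive. \qed

\section{Energy of plates and immersions of closed surfaces}\label{sec:proofs}

\subsection{Extending a disc to the plane}

On a disc, the curvature form determines the conformal factor only up to a harmonic function. We remove this function by a change of coordinates.

\begin{lemma}\label{lem:extend}
There is $\e_2>0$ with the following property. Suppose that $\varphi\in L^\infty(\D)$ and $f\in\Hardy(\R^2)$ satisfy $-\Delta\varphi=f$ on $\D$ and $\|\varphi\|_\infty+\|f\|\le\e_2$. Then there are an injective holomorphic map $\Phi:\D\to\mathbb C$ and a function $f'\in\Hardy(\R^2)$ such that
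\[
e^{2\varphi}\delta=\Phi^*(e^{2\varphi_{f'}}\delta),\qquad\|f'\|\le C\|f\| .
\]
\end{lemma}

\begin{proof}
Let $\mathcal K$ be the set of holomorphic functions $u$ on $\D$ with $|\operatorname{Re}u|\le1/4$ and $\operatorname{Im}u(0)=0$. It is convex, and compact under locally uniform convergence. For $u\in\mathcal K$ let $\Phi_u(z)=\int_0^ze^u$. By the Schwarz lemma,
\[
(1-|z|^2)\,|\Phi_u''/\Phi_u'|=(1-|z|^2)\,|u'|\le1/\pi .
\]
Becker's theorem \cite{Bec72} then states that $\Phi_u$ is injective and that the formula
\[
\Phi_u(z)=\Phi_u(1/\bar z)+(z-1/\bar z)\,\Phi_u'(1/\bar z)\qquad(|z|>1)
\]
extends it to a $1/\pi$-quasiconformal homeomorphism of $\mathbb C$. Off the unit circle, $|\pl_z\Phi_u|$ lies between $e^{-1/4}$ and $e^{1/4}$. Hence the extension is bi-Lipschitz with an absolute constant.

Let $f_u\,dx$ be the push-forward of $f\,dx$ under $\Phi_u$. A bi-Lipschitz map sends atoms to bounded multiples of atoms, so $\|f_u\|\le C\|f\|$. By conformal invariance, $\varphi-\varphi_{f_u}\circ\Phi_u$ is harmonic on $\D$. It is bounded by $1/4$ if $\e_2$ is small, so it is the real part of a unique $\mathcal T(u)\in\mathcal K$. We have
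\[
\varphi_{f_u}(\Phi_u(z))=\varphi_f(z)-\frac1{2\pi}\int\log\frac{|\Phi_u(z)-\Phi_u(\zeta)|}{|z-\zeta|}\,f(\zeta)\,d\zeta ,
\]
and the logarithm is uniformly bounded. Dominated convergence shows that $\mathcal T$ is continuous. By the Schauder--Tychonoff theorem it has a fixed point $u$. For this $u$ we have $\varphi=\varphi_{f_u}\circ\Phi_u+\log|\Phi_u'|$, as required.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:energy}}

The area of $\S$ is comparable to $1$, so the normalization in \eqref{eq:KS} affects only the constants.

\paragraph{Lower bound}
Let $F\in W^{2,2}(\D;\R^n)$ be an isometric immersion, and let $e_i=e^{-\varphi}\pl_iF$ for $i=1,2$. Let $\varphi_0$ solve $\Delta\varphi_0=\Delta\varphi$ with zero boundary values. Then $\|\varphi_0\|_\infty\le2\|\varphi\|_\infty$ by the maximum principle. Since $|K|\le\frac12|\II_F|^2$,
\[
\int_\D|\nabla\varphi_0|^2\,dx=\int_\D\varphi_0K\,dA\le\|\varphi\|_\infty\int_\D|\II_F|^2\,dA .
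\]
Rotate $(e_1,e_2)$ by a suitable harmonic conjugate of $\varphi-\varphi_0$. By \eqref{eq:omega}, the new frame satisfies $e_1'\cdot de_2'=\pl_2\varphi_0\,dx_1-\pl_1\varphi_0\,dx_2$. Hence $de_1'\wedge de_2'=-\Delta\varphi$, and
\[
\int_\D\big(|\nabla e_1'|^2+|\nabla e_2'|^2\big)\,dx=\int_\D|\II_F|^2\,dA+2\int_\D|\nabla\varphi_0|^2\,dx\lesssim\int_\D|\II_F|^2\,dA .
\]
Extend $e_1'$ and $e_2'$ to the plane by inversion in the unit circle, which doubles their Dirichlet integrals. Now \eqref{eq:CLMS} gives $\|K\,dA\|_{\Hardy(\D)}\lesssim\int|\II_F|^2\,dA$, and part 1 follows from \eqref{eq:KS}.

\paragraph{Upper bound}
Choose an extension $f$ of $-\Delta\varphi$ with $\|f\|\lesssim\|K\,dA\|_{\Hardy(\D)}$. For $\e_0$ small, Lemma~\ref{lem:extend} gives $\Phi$ and $f'$, and Theorem~\ref{thm:plane} applied to $f'$ gives $F$ and $q$. Then $F\circ\Phi$ is an isometric immersion of $(\D,g)$ with normal frame $e_\alpha\circ\Phi$. By conformal invariance of the Dirichlet integral,
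\[
\int_\D\Big(2|\II_{F\circ\Phi}|^2+\sum_{\alpha,\beta\ge3}|(e_\alpha\circ\Phi)\cdot d(e_\beta\circ\Phi)|^2\Big)\,dA\le2\int_{\R^2}|\nabla q|^2\,dx\lesssim\|f\| .
\]
The metric $g$ is smooth on $\overline\D$ and the covariant Hessian of $F\circ\Phi$ is its second fundamental form. Thus $F\circ\Phi\in W^{2,2}(\D)$. For $n>n_0$ we add constant normal vectors. Part 2 now follows from \eqref{eq:KS}, for every $n\ge n_0$. \qed

\subsection{Proof of Theorem~\ref{thm:nash}}

Clearly 2 implies 1. Assume 1, and write $g=e^{2\psi}\delta$ in local isothermal coordinates. Then $\psi$ and $e_i=e^{-\psi}\pl_iF$ are bounded and of class $W^{1,2}_{\rm loc}$. Statement 3 follows from \eqref{eq:gauss} and \eqref{eq:CLMS}, after cutting off the $e_i$. It remains to prove that 3 implies 2.

\paragraph{Local immersions}
Suppose that $-\Delta\psi=f$ near the origin, with $f\in\Hardy$. Then $\psi$ differs from $\varphi_f$ by a harmonic function, so it is continuous. Write $f=f_0+f_1$, with $f_0$ a finite sum of wavelets and $\|f_1\|$ as small as we like. For small $r$, the function $\psi_r(z)=\psi(rz)-\psi(0)$ is uniformly small on $\D$, and there
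\[
-\Delta\psi_r=r^2f_0(rz)+r^2f_1(rz).
\]
The first term is bounded by $Cr^2$ on $\D$, so it has an extension of Hardy norm $O(r^2)$. The second term has norm at most $C\|f_1\|$, by dilation invariance. Lemma~\ref{lem:extend} and Theorem~\ref{thm:plane} therefore apply to $\psi_r$. We conclude that a metric with curvature in $\Hardy$ is induced, near each point, by a Lipschitz map into $\R^{n_0}$ of class $W^{2,2}$.

\paragraph{Subtracting a smooth metric}
Fix $0<c<\inf e^{2\varphi}$. We claim that $g'=g-cg_0$ also has curvature in $\Hardy$. Let $F$ be a local immersion for $g$ as above, and let $X$ be a smooth isometric embedding of $cg_0$ \cite{Nas56}. The pair $(F,X)$ induces $g'$ from the indefinite scalar product $|dF|^2-|dX|^2$. Writing $g'=e^{2\psi'}\delta$ locally, the vectors $e^{-\psi'}\pl_i(F,X)$ are bounded and of class $W^{1,2}$. By \eqref{eq:gauss}, $\Delta\psi'$ is locally a signed sum of Jacobians of $W^{1,2}$ functions. The claim follows from \eqref{eq:CLMS}.

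\paragraph{Patching}
We use a classical device; see \cite{GR70}. By the previous two steps, $g'$ has local isometric immersions into $\R^{n_0}$. Take a sufficiently fine triangulation of $\S$, and cover $\S$ by the open stars $O_i$ of the vertices of its barycentric subdivision. Each $O_i$ carries an isometric immersion $F_i$ of $g'$, and the $O_i$ fall into three families of pairwise disjoint sets. Choose $\chi_i\in C_c^\infty(O_i)$ with $\sum\chi_i^2=1$.

For $R>0$, let $\mathcal C_R:\R^{n_0}\to\R^{2n_0}$ wrap each coordinate axis isometrically around a circle of radius $R/\sqrt{n_0}$. This map is a smooth isometric immersion with $|\mathcal C_R|=R$. Therefore $\chi_i\,(\mathcal C_R\circ F_i)$ is a $W^{2,2}$ map on $\S$ that induces $\chi_i^2g'+R^2d\chi_i^2$. Add these maps within each of the three families, and take the direct sum of the results. We obtain a map into $\R^{6n_0}$ that induces
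\[
g'+R^2\sum_id\chi_i^2 .
\]
For $R$ small, $cg_0-R^2\sum_id\chi_i^2$ is a smooth Riemannian metric. By Nash's theorem it has a smooth isometric embedding in $\R^{17}$. The direct sum of the two maps is injective, is of class $W^{2,2}$, and induces $g$. This proves the theorem with $N=6n_0+17$. \qed

\end{document}
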